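\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ul}{\underline{u}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Dirichlet problem on Hermitian manifolds]{Optimal regularity in the Dirichlet problem for fully non-linear elliptic equations on Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming only ellipticity, concavity and the existence of an admissible subsolution, we prove a global $C^2$ estimate for Hessian type equations on compact Hermitian manifolds with arbitrary smooth boundary. The estimate is uniform as the equation degenerates. The Dirichlet problem therefore has a smooth solution in the non-degenerate case, and a solution of class $C^{1,1}$ up to the boundary in the degenerate case.
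\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(\bar M,J,\omega)$ is a compact connected Hermitian manifold of complex dimension $n\geq2$, with interior $M$, smooth nonempty boundary $\partial M$ and Riemannian metric $g$. We fix an open symmetric convex cone $\Gamma\subsetneq\mathbb R^n$ with vertex $0$ which contains the positive cone $\Gamma_n$, and a smooth symmetric function $f$ on $\Gamma$. We consider the Dirichlet problem
\begin{equation}\label{main}
f(\lambda(\fg[u]))=\psi\ \text{ in }M,\qquad u=\varphi\ \text{ on }\partial M,
\end{equation}
where $\lambda(\cdot)$ denotes the eigenvalues with respect to $\omega$ and
\[
\fg[u]=\chi+\sqrt{-1}\partial\bar\partial u+W(du).
\]
Here $\chi$ is a smooth real $(1,1)$-form and $W$ is a smooth linear bundle map from real $1$-forms to real $(1,1)$-forms. The standard case is $W=0$. A function $u\in C^2(\bar M)$ is \emph{admissible} if $\lambda(\fg[u])\in\Gamma$ on $\bar M$.

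The two basic hypotheses, which go back to Caffarelli--Nirenberg--Spruck \cite{CNS3}, are
\begin{gather}
f_i:=\partial f/\partial\lambda_i>0\ \text{ in }\Gamma,\quad 1\leq i\leq n,\label{elliptic}\\
f\text{ is concave in }\Gamma.\label{concave}
\end{gather}
An obvious necessary condition for an admissible solution to exist is that there be an admissible $\ul\in C^2(\bar M)$ with
\begin{equation}\label{sub}
f(\lambda(\fg[\ul]))\geq\psi\ \text{ in }\bar M,\qquad \ul=\varphi\ \text{ on }\partial M.
\end{equation}
The problem is \emph{non-degenerate} if
\begin{equation}\label{nondeg}
\delta_{\psi,f}:=\inf_M\psi-\sup_{\partial\Gamma}f>0,\qquad
\sup_{\partial\Gamma}f:=\sup_{\lambda_0\in\partial\Gamma}\limsup_{\lambda\to\lambda_0}f(\lambda).
\end{equation}
Existence theorems for general $f$ on Hermitian manifolds have also required at least one of the growth conditions
\begin{gather}
\lim_{t\to+\infty}f(t\lambda)=\sup_\Gamma f\quad\text{for all }\lambda\in\Gamma,\label{ray}\\
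\lim_{t\to+\infty}f(\lambda_1,\dots,\lambda_{n-1},\lambda_n+t)=\sup_\Gamma f\quad\text{for all }\lambda\in\Gamma.\label{unbounded}
\end{gather}

We recall what is known for $W=0$. On domains in $\mathbb C^n$ the problem was treated in \cite{CKNS,Guan98,Li}. On Hermitian manifolds it was solved for the Monge--Amp\`ere equation in \cite{GuanLi,Boucksom}, for inverse $\sigma_k$ equations in \cite{GuanSun} and for $k$-Hessian equations in \cite{CP}; see also \cite{FGZ}, and \cite{Trudinger,Guan23} for the real case. For general $f$ the difficulty lies in the gradient bound. By the blow-up method of \cite{Chen,DK,Sz}, it follows from a boundary estimate of the form
\begin{equation}\label{quant}
\sup_{\partial M}\Delta u\leq C\big(1+\sup_M|\nabla u|^2\big).
\end{equation}
Other approaches to the gradient bound were found recently by Chu--Liu \cite{CL}, for $k$-Hessian equations on K\"ahler manifolds, and by Guo--Song \cite{GS}, on closed manifolds.

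Yuan \cite[Theorems 1.1 and 1.2]{Y3} proved \eqref{quant} and solved \eqref{main} under all of \eqref{elliptic}--\eqref{unbounded}, with a constant depending on $\delta_{\psi,f}^{-1}$. In \cite{Y5} condition \eqref{ray} was removed, while \eqref{unbounded} was kept, with $\sup_\Gamma f=+\infty$. If the Levi form of $\partial M$ satisfies a pseudoconcavity condition determined by $\Gamma$, one may instead keep \eqref{ray} and drop \eqref{unbounded}. In that case degenerate equations have $C^{1,\alpha}$ solutions with bounded Laplacian \cite{Y2,Y4}.

Regularity of class $C^{1,1}$ for degenerate equations was proved by Krylov \cite{Krylov} on Euclidean domains which are strictly convex in a sense adapted to the operator. Ivochkina--Trudinger--Wang \cite{ITW} simplified his proof for real Hessian equations. The preprint \cite{DP} of Dinew--Pli\'s treats the complex Monge--Amp\`ere equation on domains which carry a strictly plurisubharmonic subsolution.

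We remove the two growth conditions and the dependence on $\delta_{\psi,f}$ at the same time, for arbitrary boundary, and we bound the full real Hessian $\nabla^2u$. To describe the constants, call a subsolution \emph{$\theta$-strict}, where $0<\theta\leq1$, if
\begin{equation}\label{strict}
\lambda(\fg[\ul])-\theta\one\in\Gamma,\qquad f(\lambda(\fg[\ul])-\theta\one)\geq\psi+\theta\quad\text{in }\bar M,
\end{equation}
with $\one=(1,\dots,1)$. This is not an extra hypothesis. By Lemma \ref{lem-strict}, every admissible subsolution can be perturbed to a $\theta$-strict one, and neither the perturbation nor $\theta$ depends on $\psi$.

\begin{theorem}\label{thm-est}
Assume \eqref{elliptic} and \eqref{concave}. Let $\varphi,\psi\in C^\infty(\bar M)$, let $\ul\in C^2(\bar M)$ be a $\theta$-strict subsolution, and suppose
$|\varphi|_{C^4(\bar M)}+|\psi|_{C^2(\bar M)}+|\ul|_{C^2(\bar M)}\leq A_0$.
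Then every admissible solution $u\in C^3(M)\cap C^2(\bar M)$ of \eqref{main} satisfies
\begin{equation}\label{est1}
\sup_{\bar M}|\nabla^2u|\leq C\big(1+\sup_M|\nabla u|^2\big),
\end{equation}
where $C$ depends only on $(\bar M,J,\omega)$, $\chi$, $W$, $\theta$ and $A_0$. Moreover
\begin{equation}\label{est2}
|u|_{C^2(\bar M)}\leq C',
\end{equation}
where $C'$ depends only on these data and on $(f,\Gamma)$. Neither constant depends on $\delta_{\psi,f}$.
\end{theorem}

In the non-degenerate case, the necessary condition \eqref{sub} is therefore sufficient.

\begin{theorem}\label{thm-smooth}
Assume \eqref{elliptic} and \eqref{concave}, and let $\varphi,\psi\in C^\infty(\bar M)$ satisfy \eqref{nondeg}. Then \eqref{main} has an admissible solution $u\in C^\infty(\bar M)$ if and only if it has an admissible subsolution $\ul\in C^2(\bar M)$. The solution is unique.
\end{theorem}

\begin{theorem}\label{thm-deg}
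Assume \eqref{elliptic} and \eqref{concave}, and that $f$ extends continuously to $\bar\Gamma$. Let $\varphi\in C^{3,1}(\bar M)$ and $\psi\in C^{1,1}(\bar M)$, with $\psi\geq\sup_{\partial\Gamma}f$. If there is an admissible subsolution $\ul\in C^2(\bar M)$, then there is a unique $u\in C^{1,1}(\bar M)$ such that $u=\varphi$ on $\partial M$ and
\[
\lambda(\fg[u])\in\bar\Gamma,\qquad f(\lambda(\fg[u]))=\psi\qquad\text{almost everywhere in }M.
\]
\end{theorem}

Both theorems apply to all Hessian quotients $f=(\sigma_k/\sigma_l)^{1/(k-l)}$, $1\leq l<k\leq n$, for which \eqref{unbounded} fails. Theorem \ref{thm-deg} is sharp in three respects (Section \ref{sec-ex}): the solution need not be $C^2$; the class $C^{3,1}$ cannot be replaced by $C^{3,\gamma}$ with $\gamma<1$; and a subsolution with eigenvalues only in $\bar\Gamma$ does not suffice.

Since $W$ is arbitrary, we also cover the equation used in \cite{STW} to prove Gauduchon's conjecture. Its Dirichlet problem was solved in \cite{Y3} for positive right-hand sides, and in \cite{Y2} for degenerate ones when the boundary is mean pseudoconcave. Let $\tilde\chi$ and $\tilde W$ be of the same type as $\chi$ and $W$, write $\Delta u=\tr_\omega\sqrt{-1}\partial\bar\partial u$, and put
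\[
\tilde\omega[u]=\tilde\chi+\tfrac1{n-1}\big(\Delta u\,\omega-\sqrt{-1}\partial\bar\partial u\big)+\tilde W(du).
\]

\begin{corollary}
Let $\varphi\in C^{3,1}(\bar M)$ and $0\leq\psi\in C^{1,1}(\bar M)$. Suppose that some $\ul\in C^2(\bar M)$ with boundary value $\varphi$ satisfies $\tilde\omega[\ul]>0$ and $\tilde\omega[\ul]^n\geq\psi^n\omega^n$ on $\bar M$. Then there is a unique $u\in C^{1,1}(\bar M)$ with boundary value $\varphi$ such that $\tilde\omega[u]\geq0$ and $\tilde\omega[u]^n=\psi^n\omega^n$ almost everywhere.
\end{corollary}

This is Theorem \ref{thm-deg} with $\chi=(\tr_\omega\tilde\chi)\omega-(n-1)\tilde\chi$, $W=(\tr_\omega\tilde W)\omega-(n-1)\tilde W$ and $f=\prod_i\big(\frac1{n-1}\sum_{j\neq i}\lambda_j\big)^{1/n}$, on the cone where all these sums are positive.

Section \ref{sec2} reduces \eqref{est1} to three propositions, which are proved in Sections \ref{sec3} and \ref{sec4}. Section \ref{sec5} contains the gradient bound, the existence proofs and the examples. The lemma on subsolutions is in Appendix \ref{app}.

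\section{Sketch of proof}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} the hypotheses of Theorem \ref{thm-est} are in force. By Schauder theory $u$ is smooth in $M$. We put
\[
K=1+\sup_M|\nabla u|,
\]
and write $\sigma$ for the distance to $\partial M$ and $\nu=\nabla\sigma$ near $\partial M$. A constant is \emph{uniform} if it depends only on $(\bar M,J,\omega)$, $\chi$, $W$, $\theta$ and $A_0$. The symbols $C,C_0,C_1,\dots$ and $O(\cdot)$ refer to uniform constants, while $C_\ep$ and $C_A$ may also depend on the indicated parameter.

\begin{proposition}\label{prop-int}
There is a uniform constant $C$ such that, for every nonempty open set $\Omega\subset M$, with boundary $\partial\Omega$ taken in $\bar M$,
\[
\sup_\Omega|\nabla^2u|\leq C\big(K^2+\sup_{\partial\Omega}|\nabla^2u|\big).
\]
\end{proposition}

\begin{proposition}\label{prop-mix}
For unit vectors $X$ tangent to $\partial M$, $|\nabla^2u(X,\nu)|\leq CK$.
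\end{proposition}

Estimates of these two types are known in many settings. For the first, see \cite{HMW,Sz,Y5} for the complex Hessian and \cite{CTW,CM,CHZ,HZ} for the real Hessian. For the second, see \cite{CP,Y2}. We include proofs because we need them for general $W$ and with uniform constants. The main new estimate is the following.

\begin{proposition}\label{prop-nn}
On $\partial M$ we have $|\nabla^2u(\nu,\nu)|\leq CK^2$.
\end{proposition}

The purely tangential second derivatives are $O(K)$ on $\partial M$ by the boundary condition. So the three propositions give \eqref{est1}.

In \cite{CNS3,Y3} the double normal derivative is recovered from the equation, after showing that the tangential part of $\fg[u]$ stays away from the boundary of the projection of $\Gamma$. This is where \eqref{nondeg} and \eqref{unbounded} enter. We follow instead the scheme of Krylov \cite{Krylov,ITW}. If $m_0$ is the maximum of the double normal derivative, we show that $u_\nu|_{\partial M}$ is semiconcave with constant $C\ep m_0+C_\ep K^2$. A barrier argument then bounds $m_0$ by a uniform multiple of this constant. The use of infinitesimal rotations and dilations in differentiating the equation also goes back to \cite{CNS3,Krylov}.

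Krylov's argument relies on the symmetries of Euclidean space and on the convexity of the boundary, and we have neither. In place of the symmetries, we apply the maximum principle on $TM$, where a rotation has to be chosen at one point only. In place of convexity, we construct a barrier from $u-\ul$ and $\sigma$ for which a suitable dilation cancels the one singular term of unknown sign (Lemma \ref{lem-layer}).

\section{Proof of Proposition \ref{prop-int}}\label{sec3}

\subsection{Preliminaries}

Fix $d_1\in(0,\frac12]$ such that $\{\sigma\leq2d_1\}$ is a smooth geodesic collar. Let $\zeta$ be a cutoff function supported in this collar and equal to $1$ near $\{\sigma\leq d_1\}$. With $\nabla$ the Levi-Civita connection, define a torsion-free connection by
\[
D_XY=\nabla_XY+\zeta\,\nabla^2\sigma(X,Y)\,\nu .
\]
Then $D^2h=\nabla^2h-\zeta h_\nu\nabla^2\sigma$, so that
\begin{equation}\label{affine}
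D^2\sigma=0\quad\text{in }\{\sigma\leq d_1\}.
\end{equation}
We set
\[
v=u-\ul,\qquad w=u-\varphi,\qquad H=D^2w .
\]
Since $H=\nabla^2u+O(K)$, it suffices to prove the three propositions for $H$.

We use $g=\langle\cdot,\cdot\rangle$ to identify vectors with covectors and bilinear forms with endomorphisms; $|T|$ is the operator norm. A real $(1,1)$-form $\Theta$ is identified with the $J$-invariant symmetric form $\Theta(\cdot,J\cdot)$. Let $\pi G=\frac12(G+G(J\cdot,J\cdot))$. Then $\fg[h]=\chi+\pi D^2h+\hat W(dh)$ for a fixed smooth bundle map $\hat W$ of the same type as $W$. Hence
\[
\fg[u]=\pi G,\qquad\text{where }\ G=H+Z,\quad Z=\fg[\varphi]+\hat W(dw).
\]
As $\Gamma\subset\{\sum\lambda_i>0\}$, we have
\begin{equation}\label{trace}
\tr H\geq-CK .
\end{equation}
Thus upper bounds for $H$ give bounds for $|H|$.

Let $p\in M$, and let $e_1,Je_1,\dots,e_n,Je_n$ be an orthonormal eigenbasis of $\fg[u]$ at $p$. Put $\kappa=(1+\sum f_i)^{-1}$, with $f_i$ evaluated at $\lambda(\fg[u](p))$. Let $X_1,\dots,X_{2n}$ be the vectors $\sqrt{\kappa f_i/2}\,e_i$ and $\sqrt{\kappa f_i/2}\,Je_i$, so that $\sum|X_m|^2=\kappa\sum f_i\leq1$. The function $\Theta\mapsto f(\lambda(\Theta))$ is concave \cite{CNS3}. Therefore
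\begin{equation}\label{support}
\sum_m(\Theta-\fg[u])(X_m,X_m)\geq\kappa\big(f(\lambda(\Theta))-\psi(p)\big)
\end{equation}
for every real $(1,1)$-form $\Theta$ at $p$ with $\lambda(\Theta)\in\Gamma$. The normalized linearized operator is
\[
Lh=\sum_mD^2h(X_m,X_m)+dh(b),
\]
where the vector $b=O(1)$ is defined by $dh(b)=\sum_m\hat W(dh)(X_m,X_m)$. Taking $\Theta=\fg[\ul]-\theta\omega$ in \eqref{support} gives
\begin{equation}\label{Lv}
Lv\leq-\theta .
\end{equation}
We also have
\begin{equation}\label{vsigma}
C^{-1}\sigma\leq v\leq C\sigma\quad\text{in }\bar M.
\end{equation}
Indeed, let $\tilde\sigma$ be smooth, positive in $M$ and equal to $\sigma$ near $\partial M$. For a small uniform $c>0$ we have $L(v-c\tilde\sigma)<0$, so $v\geq c\tilde\sigma$. On the other hand $u\leq\check u$, where $\check u$ solves the linear problem $\tr_\omega\fg[\check u]=0$ in $M$, $\check u=\varphi$ on $\partial M$.

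For an endomorphism or a covector $T$ at $p$ we write
\[
|T|_L=\Big(\sum_m|TX_m|^2\Big)^{1/2}\leq|T|.
\]
In particular $|Y|_L^2=\sum_m\langle Y,X_m\rangle^2=|JY|_L^2$ for a vector $Y$, and the chain rule reads $L(\eta(h))=\eta'Lh+\eta''|dh|_L^2$. For endomorphisms $T$ we put
\[
[T]=\sum_mH(TX_m,X_m),\qquad N=\sup_{|T|\leq1}|[T]| .
\]
Then $|[T]|\leq|T|_L|H|_L$, and so $N\leq|H|_L$. Finally, $\fu$ denotes the space of skew-symmetric endomorphisms of $T_pM$ which commute with $J$.

\subsection{Differentiating the equation}

We compute in normal coordinates of $D$ at $p$. They identify a neighborhood of $p$ with an open subset of $T_pM$, and the nearby tangent spaces with $T_pM$. The Christoffel symbols $c_{ij}^l$ vanish at $0$. Their derivatives at $0$, and those of the background tensors, are bounded independently of $p$. Subscripts on $w$ denote partial derivatives in these coordinates.

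Let $\xi\in T_pM$ be a unit vector and $B$ an endomorphism of $T_pM$. For a function $\Phi$ on $TM$ define, at the point $(p,\xi)$,
\begin{equation}\label{defL}
\cL_B\Phi=\sum_m\frac{d^2}{dt^2}\Big|_{t=0}\Phi(tX_m,\xi+tBX_m)+\frac{d}{dt}\Big|_{t=0}\Phi(tb,\xi).
\end{equation}
If $\Phi$ has a local maximum at $(p,\xi)$ and is smooth along these curves, then $\cL_B\Phi\leq0$. We write $q$ for the function $q(x,\xi)=H_x(\xi,\xi)$, and $|\xi|^2$ for the function $g_x(\xi,\xi)$.

\begin{lemma}\label{lem-diff}
For $P\in\fu$, and for vector fields $Y$ with uniformly bounded $C^2$ norm,
\begin{equation}\label{first}
|[P]|\leq CK|P|,\qquad |[I]|\leq|Lv|+CK,\qquad |L(Yw)|\leq C(K+N).
\end{equation}
Moreover, for each unit $\xi\in T_pM$ there is an endomorphism $S=O(1)$ such that, for all $P\in\fu$ and $r\in\mathbb R$,
\begin{align}
\cL_{S+P}\,q&\geq-C(1+|P|_L)|H\xi|-C(1+|P||P|_L)(K+|H|_L),\label{second1}\\
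\cL_{S+P+rI}\,q&\geq-4rH(\xi,b)-C(1+|P|)|H\xi|\label{second2}\\
&\qquad-C(1+|P|^2+r^2)(K+N).\notag
\end{align}
\end{lemma}

\begin{proof}
Using a smooth unitary frame, choose complex linear isometries $e(x):T_pM\to T_xM$ with $e(0)=I$ and with uniformly bounded first and second derivatives at $0$. Put $S=\partial_\xi e(0)$ and $R_t=e(t\xi)\exp(tP)$. At $t=0$,
\[
R'=B_0:=S+P,\qquad R''=\partial_\xi^2e+2SP+P^2 .
\]
In particular $|R''|\leq C(1+|P|^2)$ and $|R''|_L\leq C(1+|P||P|_L)$.

Keeping $\kappa$ and $X_m$ frozen at $p$, consider
\[
\phi(t)=\sum_mG_{t\xi}(R_tX_m,R_tX_m)-\kappa\psi(t\xi).
\]
The vectors $R_tX_m$ come in pairs $X,JX$, so $G$ may be replaced here by $\fg[u]$. The form $\Theta=R_t^*(\fg[u](t\xi))$ satisfies $f(\lambda(\Theta))=\psi(t\xi)$. Hence \eqref{support} says that $\phi(t)\geq\phi(0)$. With summation over $m$ understood from now on, we obtain
\begin{gather}
\partial_\xi G(X_m,X_m)+2G(B_0X_m,X_m)=\kappa\,\partial_\xi\psi,\label{d1}\\
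\begin{split}
\partial^2_\xi G(X_m,X_m)&+4\partial_\xi G(B_0X_m,X_m)\\
&+2G(B_0X_m,B_0X_m)+2G(R''X_m,X_m)\geq-C.
\end{split}\label{d2}
\end{gather}
From $H_{ij}=w_{ij}-c_{ij}^lw_l$ and the definition of $Z$ we have, at the origin,
\begin{align*}
\partial_lH_{ij}&=w_{ijl}+O(K),&
\partial_\xi^2H_{ij}&=w_{ij\xi\xi}+O(K+|H\xi|),\\
Z&=O(K),&
\partial_\xi Z&=O(K+|H\xi|),
\end{align*}
and
\begin{align*}
\partial_\xi Z(X_m,X_m)&=H(\xi,b)+O(K),\\
\partial_\xi^2Z(X_m,X_m)&=w_{\xi\xi b}+O(K+|H\xi|),\\
\partial_{X_m}^2H(\xi,\xi)&=w_{\xi\xi X_mX_m}+O(K+N).
\end{align*}
In the last line we used that $(\partial_{X_m}c^l_{ij})\xi^i\xi^jw_{lX_m}=[T]$ for some $T=O(1)$.

Subtracting from \eqref{d1} its case $P=0$ gives $G(PX_m,X_m)=0$. This proves the first estimate in \eqref{first}. The second follows from $[I]=Lw-dw(b)$ and $L(w-v)=O(1)$. The case $P=0$ of \eqref{d1} reads
\begin{equation}\label{third}
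w_{\xi X_mX_m}+H(\xi,b)=O(K+N).
\end{equation}
Since $L(Yw)=w_{YX_mX_m}+H(Y,b)+2[\partial Y]+O(K)$, the third estimate follows.

By \eqref{defL},
\[
\cL_Bq=\partial_{X_m}^2H(\xi,\xi)+4\partial_{X_m}H(\xi,BX_m)+2H(BX_m,BX_m)+\partial_bH(\xi,\xi).
\]
For $B=B_0$, both this expression and the left side of \eqref{d2} contain the terms
\[
w_{\xi\xi X_mX_m}+w_{\xi\xi b}+4w_{\xi,X_m,B_0X_m}+2H(B_0X_m,B_0X_m).
\]
Estimating the remaining terms by the formulas above, we find
\[
\cL_{B_0}q\geq-2[R'']-C\big\{(1+|P|_L)|H\xi|+N+(1+|P||P|_L)K\big\}.
\]
The bound $|[R'']|\leq|R''|_L|H|_L$ now gives \eqref{second1}. The bound $|[R'']|\leq|R''|N$ gives \eqref{second2} for $r=0$. Finally,
\[
\cL_{B_0+rI}\,q-\cL_{B_0}q=4r\,\partial_{X_m}H(\xi,X_m)+4r[B_0]+2r^2[I],
\]
so \eqref{third} yields \eqref{second2} for all $r$.
\end{proof}

\subsection{Completion of the proof}

Write $|\nabla w|^2=\sum_j(E_jw)^2$ in a local orthonormal frame. Since $d(E_jw)=HE_j+O(K)$, \eqref{first} gives
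\begin{equation}\label{Lgrad}
L|\nabla w|^2\geq|H|_L^2-CK^2,\qquad \big|d|\nabla w|^2\big|_L\leq CK(K+|H|_L).
\end{equation}
We use a weight of Hou--Ma--Wu type \cite{HMW},
\[
\Psi=\eta(v)-\tau K^{-2}|\nabla w|^2,\qquad \eta(v)=-e^{A(\sup_M v-v)} .
\]
The uniform constants $A\geq1$ and $\tau\in(0,1]$ will be chosen below. Note that $\eta'\geq A$, that $\eta''=-A\eta'$, and that $\Psi$ and $\eta'$ are bounded in terms of $A$.

Let $\Lambda$ be the maximum of $e^{-\Psi}q$ over the unit vectors based in $\bar\Omega$, attained at $(p,\xi)$. Put $\mu=H_p(\xi,\xi)$. By \eqref{trace} it is enough to show that $\mu\leq CK^2$ when $p\in\Omega$. In that case $\Phi=q-\Lambda e^\Psi|\xi|^2$ has a local maximum at $(p,\xi)$, and $H\xi=\mu\xi$. Put $\gamma=\eta'\nabla v$ at $p$. We may assume
\begin{equation}\label{mularge}
K(1+|\gamma|)\leq\tau\mu,
\end{equation}
since otherwise $\mu\leq C_A\tau^{-1}K^2$ and we are done. In the following computation the constants are independent of $A$ and $\tau$.

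Define a complex linear endomorphism $T$, with adjoint $T^*$, by
\[
TX=-\tfrac12\big(\langle\gamma,X\rangle\xi+\langle J\gamma,X\rangle J\xi\big),\quad
T^*X=-\tfrac12\big(\langle\xi,X\rangle\gamma+\langle J\xi,X\rangle J\gamma\big).
\]
Take $P=T-T^*\in\fu$ and $B=S+P$, and set $a_1=|\gamma|_L$, $a_2=|H|_L/K$. We have $|P|\leq|\gamma|$ and $|T|_L^2=\frac12a_1^2$. From $\mu|\xi|_L=|H\xi|_L\leq|H|_L$ and \eqref{mularge} we get $|T^*|_L\leq|\gamma||\xi|_L\leq\tau a_2$. Thus $|P|_L\leq a_1+\tau a_2$, and \eqref{second1} together with \eqref{mularge} gives
\begin{equation}\label{int1}
\mu^{-1}\cL_Bq\geq-C(1+\tau a_2)(1+a_1+\tau a_2).
\end{equation}

Directly from \eqref{defL},
\[
e^{-\Psi}\cL_B(e^\Psi|\xi|^2)=L\Psi+Q(d\Psi,B)+O(1+|d\Psi|_L+|B|_L),
\]
where $Q$ is the quadratic form
\[
Q(\ell,B)=|\ell|_L^2+4\ell(X_m)\langle\xi,BX_m\rangle+2|B|_L^2 .
\]
Our choice of $T$ gives $Q(\gamma,T)=a_1^2-2a_1^2+a_1^2=0$. By \eqref{Lgrad} and the bound for $|T^*|_L$, we have $|d\Psi-\gamma|_L+|B-T|_L\leq C(1+\tau a_2)$. Hence
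\begin{equation}\label{int2}
e^{-\Psi}\cL_B(e^\Psi|\xi|^2)\leq L\Psi+C(1+\tau a_2)(1+a_1+\tau a_2).
\end{equation}
By \eqref{Lv} and \eqref{Lgrad}, $L\Psi\leq-\theta\eta'-Aa_1^2/\eta'-\tau a_2^2+C$. Combining this with \eqref{int1} and \eqref{int2},
\begin{align*}
0\geq\mu^{-1}\cL_B\Phi&\geq\theta\eta'+\frac{Aa_1^2}{\eta'}+\tau a_2^2-C_0a_1(1+\tau a_2)-C_0(1+\tau^2a_2^2)\\
&\geq\theta\eta'+\tau a_2^2-\Big(C_0+\frac{C_0^2\eta'}{2A}\Big)(1+\tau^2a_2^2).
\end{align*}
Choose $A$ with $\theta A>\max\{C_0^2,2C_0\}$, so that the first bracket is less than $\theta\eta'$. Then choose $\tau$ so that $\tau\theta\eta'\leq1$ on $\bar M$. The last line is now positive, a contradiction. So \eqref{mularge} fails, and Proposition \ref{prop-int} is proved. \qed

\section{Proof of Propositions \ref{prop-mix} and \ref{prop-nn}}\label{sec4}

\subsection{First ingredient: a barrier for first derivatives}

At a point of $\{\sigma\leq d_1\}$, the map $(P,r)\mapsto P^*\nu+r\nu$ from $\fu\times\mathbb R$ to the tangent space is onto, because the unitary group acts transitively on the sphere. Hence for every endomorphism $T$ there are $P\in\fu$ and $r\in\mathbb R$ with
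\begin{equation}\label{decomp}
d\sigma\circ(T+P+rI)=0,\qquad |P|+|r|\leq C|T|.
\end{equation}

Fix finitely many smooth vector fields $Y_j$ on $\{\sigma\leq d_1\}$ which span $\ker d\sigma$ at each point. As is customary in boundary estimates (compare \cite{CKNS,Guan98,CP,Y2}), we use the squares of tangential derivatives:
\[
\rho=K^{-1}\sum_j(Y_jw)^2 .
\]
Then $0\leq\rho\leq CK$, and $\rho=0$ on $\partial M$.

\begin{lemma}\label{lem-rho}
For every $A\geq1$ we have, in $\{0<\sigma\leq d_1\}$,
\[
L\rho\geq A(K+N+|d\rho|_L)-C_AK|Lv| .
\]
\end{lemma}

\begin{proof}
Let $E=(\sum_j|d(Y_jw)|_L^2)^{1/2}$. Then $|d\rho|_L\leq CE$ and $|HY_j|_L\leq E+CK$. If $d\sigma\circ T=0$, each $TX_m$ is a combination of the $Y_j$ with coefficients $O(|T||X_m|)$, so $|[T]|\leq C|T|(E+K)$. By \eqref{decomp} and \eqref{first} it follows that $N\leq C(E+K+|Lv|)$. Since $|Lv|\geq\theta$ and $K\geq1$,
\[
K+N+|d\rho|_L\leq C(E+K|Lv|).
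\]
By \eqref{first} again, $L\rho\geq2E^2/K-C(K+N)$. The lemma follows, because $2E^2/K\geq tE-t^2K/8$ for every $t>0$.
\end{proof}

For $p\in\partial M$ take coordinates $x=(x',\sigma)$ centered at $p$, with $x'$ constant along normal geodesics. Let $\Omega_p=\{|x|<d_2,\ \sigma>0\}$, where $d_2\leq d_1$ is a uniform radius.

\begin{lemma}\label{lem-barrier}
Let $h\in C^2(\Omega_p)\cap C^1(\bar\Omega_p)$ satisfy $h(p)=0$, and $|h|\leq CK$, $Lh\geq-C(K+N)$ in $\Omega_p$. Suppose that $h\leq\Lambda|x|^2$ on $\partial M\cap\bar\Omega_p$, where $\Lambda\geq0$. Then $h_\nu(p)$ is at most a uniform multiple of $\Lambda+K$.
\end{lemma}

\begin{proof}
Let $\tilde h=h+\rho-\Lambda_1|x|^2-\Lambda_2v$ with $\Lambda_2\geq0$. If $\Lambda_1$ is a large uniform multiple of $\Lambda+K$, then $\tilde h\leq0$ on $\partial\Omega_p$. If $\Lambda_2$ is a large uniform multiple of $\Lambda_1$, then Lemma \ref{lem-rho} and \eqref{Lv} give
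\[
L\tilde h\geq(\Lambda_2-CK)|Lv|-C\Lambda_1>0 .
\]
Thus $\tilde h\leq0$ in $\Omega_p$. By \eqref{vsigma}, $h\leq\Lambda_1|x|^2+C\Lambda_2\sigma$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-mix}]
By \eqref{first}, Lemma \ref{lem-barrier} applies to $h=\pm Y_jw$ with $\Lambda=0$.
\end{proof}

On the tangent bundle of the collar, let $y$ be the function $y(x,\xi)=d\sigma_x(\xi)$. Put
\[
m_0=\sup_{\partial M}|H(\nu,\nu)| .
\]
By \eqref{affine}, $\partial M$ is totally geodesic for $D$. Since $w=0$ there, $H$ vanishes on $T\partial M\times T\partial M$. Proposition \ref{prop-mix} therefore gives a uniform constant $C_1$ with
\begin{equation}\label{onbdry}
H(\xi,\xi)\leq C_1K|y||\xi|+m_0y^2\quad\text{on }\partial M.
\end{equation}

\subsection{Second ingredient: a barrier for the Hessian}

For $0<\ep\leq\frac14$ we set
\[
k=\ep^2,\quad \delta=\ep^{2/k},\quad s=\sigma+\delta,\quad V=v+\delta,\quad \beta=\ep\,V^ks^{-2k}.
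\]
Then $\delta\leq\ep$, and $C^{-1}s\leq V\leq Cs$ by \eqref{vsigma}. So $\beta$ is comparable to $\ep s^{-k}$. Since $\delta^{-k}=\ep^{-2}$ and $\ep^{-4k}$ is bounded, we have in $\{\sigma\leq d_1\}$
\begin{equation}\label{beta}
C^{-1}\ep\leq\beta\leq C\ep^{-1},\qquad \beta=\ep^{-1}\ \text{ on }\partial M,\qquad \beta\leq C\ep\ \text{ where }s\geq\ep^4 .
\end{equation}

\begin{lemma}\label{lem-layer}
There are uniform constants $0<\ep_0<d_0\leq d_1$ such that, for $0<\ep\leq\ep_0$,
\begin{equation}\label{layer}
H(\xi,\xi)\leq\Lambda_\ep\big(v|\xi|^2+\beta y^2\big)+C_1K|y||\xi|\quad\text{in }\{\sigma\leq d_0\},
\end{equation}
where
\[
\Lambda_\ep=\ep m_0+Cm_1+C_\ep K,\qquad m_1=\sup_{\{\sigma=d_0\}}|H| .
\]
\end{lemma}

\begin{proof}
Let $A\geq1$ be a uniform constant to be chosen, and let $d_0$ be so small that $Av\leq\frac14$ in $\{\sigma\leq d_0\}$. For $0<\delta'\leq\delta$ put $\alpha=\delta'+v-Av^2$. Then
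\begin{equation}\label{alpha}
\delta'+\tfrac34v\leq\alpha\leq V,\quad |d\alpha|_L\leq|dv|_L,\quad L\alpha\leq-\tfrac12|Lv|-2A|dv|_L^2 .
\end{equation}
Let $\Lambda$ be the maximum of $(q+\rho-C_1K|y|)/(\alpha+\beta y^2)$ over the unit vectors based in $\{\sigma\leq d_0\}$. It is attained at some $(p,\xi)$, and we may assume $y\geq0$ there. We shall show that $\Lambda\leq\Lambda_\ep$, with constants independent of $\delta'$. Letting $\delta'\to0$ then gives \eqref{layer}.

If $p\in\partial M$, then $\Lambda\leq\ep m_0$ by \eqref{onbdry} and \eqref{beta}. If $\sigma(p)=d_0$, then $\Lambda\leq C(m_1+K)/d_0$. It remains to prove that $\Lambda\leq C_\ep K$ when $0<\sigma(p)<d_0$, and we may assume $\Lambda\geq K$. In the rest of the proof the constants are independent of $A$, $d_0$ and $\delta'$.

By homogeneity, the function
\[
\Phi=q+\rho|\xi|^2-C_1K|y||\xi|-\Lambda\big(\alpha|\xi|^2+\beta y^2\big)
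\]
is nonpositive over $\{\sigma\leq d_0\}$, and it vanishes at $(p,\xi)$.

\smallskip
\emph{Step 1. The first order condition.} On the fibre over $p$, the function $\rho|\xi|^2-C_1K|y||\xi|$ is $CK$-Lipschitz near $\xi$. Maximality therefore implies
\begin{equation}\label{Hxi}
H\xi=\Lambda(\alpha\xi+\beta y\nu)+O(K).
\end{equation}
In particular $|H\xi|\leq C_\ep\Lambda$. For the endomorphism $TX=H(\xi,X)\xi$ we have $[T]=|H\xi|_L^2$, so $|H\xi|_L^2\leq|H\xi|N\leq C_\ep\Lambda N$. Using \eqref{Hxi} once more,
\begin{equation}\label{normal}
\beta^2y^2|d\sigma|_L^2\leq C\alpha^2+C_\ep\frac{K+N}{\Lambda}.
\end{equation}

\emph{Step 2. The choice of $B$.} Let $S$ be as in Lemma \ref{lem-diff}. By \eqref{decomp} there are $P\in\fu$ and $r_0\in\mathbb R$, both $O(1)$, with $d\sigma\circ(S+P+r_0I)=0$. We take
\[
B=S+P+(r_0+r)I,\qquad r=\frac{ky}{2s}\in[0,C_\ep].
\]
By \eqref{affine}, $\sigma$ is an affine function of the normal coordinates. So along the curves in \eqref{defL} the function $y$ takes the values $y+tr\,d\sigma(X_m)$ and $y$, respectively. These are positive for small $t$ if $y>0$, and they vanish identically if $y=0$. In both cases $\Phi$ is smooth along the curves, $\cL_B\Phi\leq0$, and $|\cL_B(|y||\xi|)|\leq C_\ep$.

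\smallskip
\emph{Step 3. The second order condition.} By \eqref{affine}, $\langle\nu,b\rangle=L\sigma$. Hence \eqref{second2} and \eqref{Hxi} give
\begin{equation}\label{lay1}
\frac{\cL_Bq}{\Lambda}\geq-2k\beta y^2\frac{L\sigma}{s}-C(\alpha+\alpha r^2+\beta y)-C_\ep\frac{K+N}{\Lambda}.
\end{equation}
Put $a_1=|dv|_L/V$ and $a_2=|d\sigma|_L/s$. Then
\[
L\log\beta=k\Big(\frac{Lv}{V}-\frac{2L\sigma}{s}-a_1^2+2a_2^2\Big),\qquad |d\log\beta|_L\leq k(a_1+2a_2).
\]
Since $k\leq\frac1{16}$, it follows that
\begin{equation}\label{lay2}
\begin{aligned}
\cL_B(\beta y^2)&=y^2L\beta+4ry\,d\beta(X_m)\,d\sigma(X_m)+2r^2\beta|d\sigma|_L^2\\
&\leq k\beta y^2\Big(\frac{Lv}{V}-\frac{2L\sigma}{s}-a_1^2+2a_2^2+k(a_1+3a_2)^2\Big)\\
&\leq k\beta y^2\Big(-\frac{\theta}{V}-\frac{2L\sigma}{s}-\frac12a_1^2+4a_2^2\Big).
\end{aligned}
\end{equation}
The terms containing $L\sigma$ in \eqref{lay1} and \eqref{lay2} are equal, so they cancel in $\cL_B\Phi$. This is the reason for our choice of $r$.

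For any function $h$ on $M$ we have
\[
\cL_B(h|\xi|^2)=Lh+O\big((1+r)|dh|_L+(1+r^2)|h|\big).
\]
We apply this to $\alpha$ and $\rho$, and use \eqref{alpha}, \eqref{lay1} and \eqref{lay2}. The result is
\begin{equation}\label{lay3}
\begin{aligned}
0\geq\frac{\cL_B\Phi}{\Lambda}\geq{}&\frac12|Lv|+2A|dv|_L^2+\frac{\theta k\beta y^2}{V}+\frac12k\beta y^2a_1^2\\
&-C_2\big(|dv|_L+\alpha+\alpha r^2+r|dv|_L+\beta y\big)-4k\beta y^2a_2^2\\
&+\frac1\Lambda\big(L\rho-C_\ep(K+N+|d\rho|_L)\big).
\end{aligned}
\end{equation}

\emph{Step 4. The negative terms.} We estimate the second line of \eqref{lay3}. We use $0\leq y\leq1$, $\alpha\leq V\leq Cs$, and the inequality $k/\beta\leq C\ep$, which follows from \eqref{beta}.
\begin{itemize}
\item First, $C_2(|dv|_L+\alpha)\leq2A|dv|_L^2+C(A^{-1}+d_0+\ep)$.
\item If $\ep_0$ is small, then
\[
C_2\alpha r^2\leq\frac{Ck^2y^2}{V}\leq\frac{\theta k\beta y^2}{2V}.
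\]
\item Next, $C_2r|dv|_L\leq Ckya_1\leq\frac12k\beta y^2a_1^2+C\ep$.
\item If $s\geq\ep^4$, then $C_2\beta y\leq C\ep$ by \eqref{beta}. If $s\leq\ep^4$, then
\[
C_2\beta y\leq\frac{\theta k\beta y^2}{2V}+\frac{C\beta V}{k}\leq\frac{\theta k\beta y^2}{2V}+C\ep .
\]
\item Finally, by \eqref{normal},
\[
4k\beta y^2a_2^2=\frac{4k}{\beta s^2}\,\beta^2y^2|d\sigma|_L^2\leq C\ep+C_\ep\frac{K+N}{\Lambda}.
\]
\end{itemize}
Insert these bounds in \eqref{lay3}, and apply Lemma \ref{lem-rho} with a parameter depending on $\ep$. We obtain
\[
0\geq\frac12|Lv|-C_3(A^{-1}+d_0+\ep)-\frac{C_\ep K}{\Lambda}|Lv| .
\]
Now fix $A$, then $d_0$, then $\ep_0$, so that $C_3(A^{-1}+d_0+\ep_0)\leq\theta/4$ and the earlier smallness requirements hold. Since $|Lv|\geq\theta$, we conclude that $\Lambda\leq4C_\ep K$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{prop-nn}}

Let $0<\ep\leq\ep_0$. We bound $m_1$ and $m_0$ in terms of $\Lambda_\ep$.

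On $\{\sigma=\ep\}$ we have $v+\beta\leq C\ep$. So \eqref{layer} and \eqref{trace} give $|H|\leq C(\ep\Lambda_\ep+K)$ there. Proposition \ref{prop-int} with $\Omega=\{\sigma>\ep\}$ yields
\begin{equation}\label{m1}
m_1\leq C(\ep\Lambda_\ep+K^2).
\end{equation}

Next let $p\in\partial M$, and use the coordinates $(x',\sigma)$ on $\Omega_p$. Let the indices $i,j,l$ refer to the variables $x'$. By \eqref{affine} the Christoffel symbols of $D$ with upper index $\sigma$ vanish, so $H_{ij}=w_{ij}+O(\sum_l|w_l|)$. Applying \eqref{layer} to vectors with $y=0$, we get the matrix inequality
\[
\Big(\frac{w_{ij}}{\sigma}\Big)\leq C\Big(\Lambda_\ep+\sum_l\frac{|w_l|}{\sigma}\Big)I\qquad\text{for }0<\sigma\leq d_0 .
\]
As $\sigma\to0$, we have $w/\sigma\to w_\sigma(x',0)$ and $w_l/\sigma\to w_{l\sigma}(x',0)$ locally uniformly. The latter limit is $O(K)$ by Proposition \ref{prop-mix}. Hence $w_\sigma(x',0)-C(\Lambda_\ep+K)|x'|^2$ is concave. The function
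\[
h=w_\sigma-w_\sigma(0)-\sum_lw_{l\sigma}(0)x_l
\]
therefore satisfies $h\leq C(\Lambda_\ep+K)|x|^2$ on $\partial M\cap\bar\Omega_p$. Also $h=O(K)$, and $Lh=O(K+N)$ by \eqref{first}. Lemma \ref{lem-barrier} gives $H(\nu,\nu)\leq C(\Lambda_\ep+K)$ at $p$. Since $H(\nu,\nu)=\tr H\geq-CK$ on $\partial M$,
\begin{equation}\label{m0}
m_0\leq C(\Lambda_\ep+K).
\end{equation}

Substituting \eqref{m1} and \eqref{m0} in the definition of $\Lambda_\ep$, we find
\[
\Lambda_\ep\leq C_4\ep\Lambda_\ep+C_\ep K^2,
\]
where $C_4$ is independent of $\ep$. Fix $\ep\leq\ep_0$ with $C_4\ep\leq\frac12$. Then $\Lambda_\ep\leq CK^2$, and \eqref{m0} gives $m_0\leq CK^2$. This proves Proposition \ref{prop-nn}, and with it \eqref{est1}. \qed

\section{Proof of the theorems}\label{sec5}

\subsection{Completion of the proof of Theorem \ref{thm-est}}

By \eqref{est1} and \eqref{vsigma}, it remains to bound $K$. We use the blow-up argument of \cite{DK,Sz}. The idea of passing to a smaller cone when \eqref{ray} fails is due to Yuan \cite{Y5}.

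\begin{theorem}[{Sz\'ekelyhidi \cite[Definition 15, Theorem 20]{Sz}}]\label{liouville}
Let $\Gamma'\subsetneq\mathbb R^n$ be an open symmetric convex cone containing $\Gamma_n$, and let $U:\mathbb C^n\to\mathbb R$ be bounded and Lipschitz. Suppose that, for every $C^2$ function $h$, we have $\lambda(h_{i\bar j})\in\overline{\Gamma'}$ at the local maxima of $U-h$, and $\lambda(h_{i\bar j})\notin\Gamma'$ at the local minima of $U-h$. Then $U$ is constant.
\end{theorem}

Suppose that there are data $\varphi_j,\psi_j,\ul_j$, with the same $\theta$ and $A_0$, and solutions $u_j$ with $K_j\to\infty$. Let $|\nabla u_j|$ attain its maximum at $p_j$. We may assume $p_j\to p_\infty\in\bar M$.

We first claim that $K_j\sigma(p_j)\to\infty$. If not, pass to a subsequence along which it is bounded. In coordinates $(x',\sigma)$, consider $(u_j-\varphi_j)(p_j+x/K_j)$ on the half ball $\{|x|\leq1,\ x_{2n}\geq0\}$. These functions tend to $0$ uniformly by \eqref{vsigma}, and they are bounded in $C^2$ by \eqref{est1}. So their gradients at $0$ tend to $0$, contrary to the choice of $p_j$.

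Take a chart at $p_\infty$ in which $(\omega,J)$ is standard at $p_\infty$. By the claim, the functions $u_j(p_j+x/K_j)$ are defined on balls which exhaust $\mathbb C^n$. They are uniformly bounded in $C^2$. A subsequence converges in $C^1_{\rm loc}$ to a bounded Lipschitz function $U$ with $dU(0)\neq0$.

Let $\Sigma=\{\lambda\in\Gamma:f(\lambda)\geq-A_0\}$, and let $\mathcal C$ be the recession cone of the closed convex set $\bar\Sigma$. It consists of the limits of sequences $\lambda^{(j)}/t_j$ with $\lambda^{(j)}\in\Sigma$ and $t_j\to\infty$. It is closed, convex and symmetric, and $\bar\Gamma_n\subset\mathcal C\subset\bar\Gamma$. Let $\Gamma'$ be its interior.

Fix $R>0$ with $\fg[\ul_j]\leq R\omega$ for all $j$. Then $f(R\one)\geq\psi_j+\theta$, so $R\one\in\Sigma$. For $\mu\in\mathcal C$, the ray $R\one+t\mu$, $t\geq0$, lies in $\Gamma\cap\bar\Sigma$. On this ray $f$ is concave and bounded below, hence nondecreasing. Thus
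\begin{equation}\label{rec}
f\geq\sup_M\psi_j+\theta\quad\text{on }R\one+\mathcal C .
\end{equation}

Let $U-h$ have a local extremum at $x_0$. After adding $\pm|x-x_0|^4$ to $h$, we may assume that it is strict. Put $h_j=h(K_j(\cdot-p_j))$. Then $u_j-h_j$ has a local extremum of the same kind at points $p_j'$ with $K_j(p_j'-p_j)\to x_0$. The vectors $\lambda^{(j)}=\lambda(\fg[h_j](p_j'))$ satisfy
\[
K_j^{-2}\lambda^{(j)}\to\lambda^\infty:=\lambda\big(\sqrt{-1}\partial\bar\partial h(x_0)\big).
\]
In the case of a maximum, $\fg[h_j]\geq\fg[u_j]$ at $p_j'$. So $\lambda^{(j)}\in\Sigma$, and $\lambda^\infty\in\mathcal C=\overline{\Gamma'}$. In the case of a minimum, suppose that $\lambda^\infty\in\Gamma'$. Then $\lambda^{(j)}\in R\one+\mathcal C$ for large $j$. Since $\fg[u_j]\geq\fg[h_j]$ at $p_j'$, we get $\psi_j(p_j')\geq f(\lambda^{(j)})$, which contradicts \eqref{rec}.

Theorem \ref{liouville} now shows that $U$ is constant. This contradiction proves \eqref{est2}. \qed

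\subsection{Proof of Theorem \ref{thm-smooth}}

A solution is a subsolution, and uniqueness follows from the comparison principle. For existence, by Lemma \ref{lem-strict} we may assume that $\ul$ is smooth. Put $\psi_0=f(\lambda(\fg[\ul]))$ and $\psi_t=(1-t)\psi_0+t\psi$, so that $\psi\leq\psi_t\leq\psi_0$ for $0\leq t\leq1$. By the same lemma, there is one function which is a $\theta$-strict subsolution for all the $\psi_t$.

Consider the set of $t\in[0,1]$ for which the problem with right-hand side $\psi_t$ has a smooth admissible solution. It contains $0$, and it is open by the implicit function theorem. The solutions are bounded in $C^2(\bar M)$ by Theorem \ref{thm-est}. By \eqref{nondeg} their eigenvalues stay in a compact subset of $\Gamma$, so the equations are uniformly elliptic and concave in the real Hessian. The Evans--Krylov estimates up to the boundary and Schauder theory (see \cite{CKNS} and \cite[Chapter 17]{GT}) then bound all higher derivatives. So the set is also closed. \qed

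\subsection{Proof of Theorem \ref{thm-deg}}

By Lemma \ref{lem-strict} we may assume that $\ul$ is $\theta$-strict. Choose smooth $\varphi_j\to\varphi$ in $C^3$, bounded in $C^4$. Choose smooth $\psi_j>\psi$ with $\psi_j\to\psi$ uniformly, bounded in $C^2$. For large $j$, the function $\ul+\varphi_j-\varphi$ is a $\theta/2$-strict subsolution for these data. Theorems \ref{thm-smooth} and \ref{thm-est} give solutions $u_j$ which are bounded in $C^2(\bar M)$. A subsequence converges in $C^1$ to some $u\in C^{1,1}(\bar M)$ with $u=\varphi$ on $\partial M$.

At almost every $p\in M$, the function $u$ has a second order Taylor polynomial $h$ in coordinates centered at $p$. Put $h^\pm=h\pm\delta|x|^2$ with $\delta>0$. Then $u_j-h^+$ has local maxima at points tending to $p$, and at these points $\fg[u_j]\leq\fg[h^+]$. Letting $j\to\infty$ and then $\delta\to0$, we get $\lambda(\fg[u])\in\bar\Gamma$ and $f(\lambda(\fg[u]))\geq\psi$ at $p$. If this inequality were strict, then $\lambda(\fg[u](p))\in\Gamma$, because $\psi\geq\sup_{\partial\Gamma}f$. For small $\delta$, the function $h^-$ would then be admissible near $p$, with $f(\lambda(\fg[h^-]))>\psi$ at $p$. This is impossible, since $\fg[u_j]\geq\fg[h^-]$ at local minima of $u_j-h^-$ tending to $p$. So $u$ is a solution.

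Let $u$ and $u'$ be two solutions, and put $u_t=(1-t)u+t\ul$ for $0<t<1$. By concavity, almost everywhere the eigenvalues of $\fg[u_t]-t\theta\omega$ lie in $\bar\Gamma$ and
\[
f(\lambda(\fg[u_t]-t\theta\omega))\geq\psi+t\theta .
\]
Suppose that $u_t-u'$ has an interior maximum. By Jensen's lemma \cite[Lemma A.3]{CIL}, for each $\delta>0$ we have $|\nabla(u_t-u')|\leq\delta$ and $\nabla^2(u_t-u')\leq\delta g$ on a set of positive measure. For small $\delta$, on this set $\fg[u']\geq\fg[u_t]-t\theta\omega$, which contradicts the equation for $u'$. Hence $u_t\leq u'$. Letting $t\to0$ gives $u\leq u'$, and by symmetry $u=u'$. \qed

\subsection{Further discussion}\label{sec-ex}

The following examples show that Theorem \ref{thm-deg} is sharp. In each of them $M\subset\mathbb C^2$, $f=(\lambda_1\lambda_2)^{1/2}$, $\Gamma=\Gamma_2$, and $\chi$, $W$, $\psi$ vanish. The function $u$ is a continuous plurisubharmonic solution of the homogeneous Monge--Amp\`ere equation, so it is the only one with its boundary values \cite{BT}. The first two examples are classical; see \cite{GaSi} and \cite{CNSdeg}.

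\begin{example}
On the unit ball let $u=\max\{2|z_1|^2-1,\,2|z_2|^2-1,\,0\}^2$. Its boundary value $\varphi=(2|z_1|^2-1)^2$ is smooth, and $\varphi+A(|z|^2-1)$ is an admissible subsolution for large $A$. But $u$ is not $C^2$.
\end{example}

\begin{example}
On the unit ball let $u=(1+\operatorname{Re}z_1)^{(3+\gamma)/2}$, where $0<\gamma<1$. On the sphere it equals the convex function $\varphi=(\frac12|z+(1,0)|^2)^{(3+\gamma)/2}\in C^{3,\gamma}$, and $\varphi+|z|^2-1$ is an admissible subsolution. But $\Delta u$ is unbounded.
\end{example}

\begin{example}
Let $t=\log|z_1|$ and $M=\{t^2+|z_2|^4<1\}$, a smooth bounded domain. The function $\varphi=|z_2|^6+2t^2$ is smooth and plurisubharmonic on $\bar M$, so it is a subsolution with eigenvalues in $\bar\Gamma$. The solution is $u=(1-t^2)^{3/2}+2t^2$, since this is a convex function of the pluriharmonic function $t$ and equals $\varphi$ on $\partial M$. Again $\Delta u$ is unbounded.
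\end{example}

\appendix

\section{A lemma on subsolutions}\label{app}

\begin{lemma}\label{lem-strict}
Assume \eqref{elliptic}. Let $\ul\in C^2(\bar M)$ be admissible, and put $\psi_0=f(\lambda(\fg[\ul]))$. Then there are $\theta>0$ and $\ul'\in C^2(\bar M)$, equal to $\ul$ on $\partial M$, such that $\ul'$ satisfies \eqref{strict} for every $\psi\leq\psi_0$. If $\ul|_{\partial M}$ is smooth, then $\ul'$ can be taken in $C^\infty(\bar M)$.
\end{lemma}

\begin{proof}
Let $\underline L$ be the linearized operator at $\ul$. It is uniformly elliptic, with continuous coefficients and no zeroth order term. We construct a smooth $h$ with $\underline Lh>0$ on $\bar M$ and $h=0$ on $\partial M$.

Since $\bar M$ is connected and $\partial M\neq\emptyset$, there is a smooth function $\phi$ on $\bar M$ without critical points. To obtain one, take a Morse function on the double of $\bar M$ and move its finitely many critical points into the other half by a diffeomorphism. (Morse functions are used for a similar purpose in \cite{Y5}.) For large $A$ and any $\delta>0$, the functions
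\[
h_1=e^{-A\sigma}-1,\qquad h_2=\delta\big(e^{A\phi}-\max_{\bar M}e^{A\phi}-1\big)
\]
satisfy $\underline Lh_1>0$ in $\{\sigma\leq d_1\}$ and $\underline Lh_2>0$ in $\bar M$. We have $h_1>h_2$ on $\partial M$, and $h_2>h_1$ on $\{\sigma=d_1\}$ if $\delta$ is small. Let $h$ be a regularized maximum of $h_1$ and $h_2$ in the collar, extended by $h_2$ outside it. The regularized maximum is convex, with nonnegative partial derivatives of sum $1$. Hence $\underline Lh>0$.

For small $t>0$, the function $\ul'=\ul+th$ is admissible and $f(\lambda(\fg[\ul']))>\psi_0$ on $\bar M$. By compactness it satisfies \eqref{strict} for some $\theta>0$. After halving $\theta$, this persists under $C^2$-small perturbations.

Finally, suppose that the boundary value is smooth. Approximate $\ul'$ in $C^2(\bar M)$ by smooth functions. Their boundary errors are smooth and tend to $0$ in $C^2(\partial M)$. Extend these errors constantly along the normals, multiply by a fixed cutoff function, and subtract. This gives smooth approximations of $\ul'$ with the correct boundary value.
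\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{Boucksom} S. Boucksom, \emph{Monge--Amp\`ere equations on complex manifolds with boundary}, in Lecture Notes in Math. 2038, Springer, 2012.

\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{CNS3} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations III}, Acta Math. 155 (1985).

\bibitem{CNSdeg} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for the degenerate Monge--Amp\`ere equation}, Rev. Mat. Iberoamericana 2 (1986).

\bibitem{Chen} X.-X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).

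\bibitem{CHZ} J. Chu, L. Huang and J. Zhang, \emph{Fully non-linear elliptic equations on compact almost Hermitian manifolds}, arXiv:2109.12566.

\bibitem{CL} J. Chu and Y. Liu, \emph{Alternative proof of the gradient estimate for complex Hessian equations}, arXiv:2609.33091.

\bibitem{CM} J. Chu and N. McCleerey, \emph{Fully non-linear degenerate elliptic equations in complex geometry}, J. Funct. Anal. 281 (2021).

\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).

\bibitem{CP} T. Collins and S. Picard, \emph{The Dirichlet problem for the $k$-Hessian equation on a complex manifold}, Amer. J. Math. 144 (2022).

\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{DK} S. Dinew and S. Ko{\l}odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017).

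\bibitem{DP} S. Dinew and S. Pli\'s, \emph{An analytic proof of the Krylov estimates for the complex Monge--Amp\`ere equation and applications}, arXiv:1706.07392.

\bibitem{FGZ} K. Feng, H. Ge and T. Zheng, \emph{The Dirichlet problem of fully nonlinear equations on Hermitian manifolds}, arXiv:1905.02412.

\bibitem{GaSi} T. Gamelin and N. Sibony, \emph{Subharmonicity for uniform algebras}, J. Funct. Anal. 35 (1980).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Guan98} B. Guan, \emph{The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function}, Comm. Anal. Geom. 6 (1998).

\bibitem{Guan23} B. Guan, \emph{The Dirichlet problem for fully nonlinear elliptic equations on Riemannian manifolds}, Adv. Math. 415 (2023).

\bibitem{GuanLi} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010).

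\bibitem{GuanSun} B. Guan and W. Sun, \emph{On a class of fully nonlinear elliptic equations on Hermitian manifolds}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{GS} B. Guo and J. Song, \emph{Stability and gradient estimates for fully nonlinear elliptic equations on hermitian manifolds}, arXiv:2609.39726.

\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010).

\bibitem{HZ} L. Huang and J. Zhang, \emph{Fully nonlinear elliptic equations with gradient terms on compact almost Hermitian manifolds}, arXiv:2112.02919.

\bibitem{ITW} N. Ivochkina, N. Trudinger and X.-J. Wang, \emph{The Dirichlet problem for degenerate Hessian equations}, Comm. Partial Differential Equations 29 (2004).

\bibitem{Krylov} N. V. Krylov, \emph{Smoothness of the payoff function for a controllable diffusion process in a domain}, Math. USSR-Izv. 34 (1990).

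\bibitem{Li} S.-Y. Li, \emph{On the Dirichlet problems for symmetric function equations of the eigenvalues of the complex Hessian}, Asian J. Math. 8 (2004).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).

\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. 219 (2017).

\bibitem{Trudinger} N. Trudinger, \emph{On the Dirichlet problem for Hessian equations}, Acta Math. 175 (1995).

\bibitem{Y2} R. Yuan, \emph{Regularity of fully non-linear elliptic equations on Hermitian manifolds. II}, arXiv:2001.09238.

\bibitem{Y3} R. Yuan, \emph{Regularity of fully non-linear elliptic equations on Hermitian manifolds. III}, arXiv:2106.14837.

\bibitem{Y4} R. Yuan, \emph{On the regularity of Dirichlet problem for fully non-linear elliptic equations on Hermitian manifolds}, arXiv:2203.04898.

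\bibitem{Y5} R. Yuan, \emph{Fully non-linear elliptic equations on complex manifolds}, arXiv:2404.12350.

\end{thebibliography}

\end{document}
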